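\documentclass[runningheads]{llncs}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts}
\usepackage{framed}
\usepackage{algorithm}
\usepackage{algpseudocode}
\newcommand{\bigo}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\CVRP}{\textrm{CVRP}}
\newcommand{\GRP}{K\mbox{-}\textrm{GRP}}

\title{A PTAS for capacitated vehicle routing\\ in the Euclidean plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
In capacitated vehicle routing we are given a depot, $n$ customers in the Euclidean plane and a capacity $Q$. The task is to serve all customers by tours from the depot, at most $Q$ customers per tour, with the least total length. Polynomial time approximation schemes were known for restricted values of $Q$. For arbitrary $Q$, the fastest scheme we know of takes $n^{f(\eps)\log\log n}$ time [Sitters, 2025]. We give a deterministic $(1+\eps)$-approximation that takes $n^{f(\eps)}$ time for every $Q$. The main tool is a matching-based argument that shrinks the interface of every recursive call in a search over separators: however many tours cross a separator, their crossings can be matched to a few bundles of equal size, and these are described by $\bigo(\log n)$ bits. The same argument gives a PTAS for the bipartite traveling salesman problem in the plane.
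\end{abstract}

\section{Introduction}

In the \emph{Capacitated Vehicle Routing Problem} ($\CVRP$), a tour starts at the depot, serves at most $Q$ customers, and returns to the depot. We look for a shortest collection of tours serving all $n$ customers. For $Q=n$ this is the traveling salesman problem, which has a polynomial time approximation scheme (PTAS) in the Euclidean plane~\cite{arora}. Whether the planar $\CVRP$ has one for every $Q$ is a long-standing question. Haimovich and Rinnooy Kan~\cite{hr} gave a PTAS for $Q=\bigo(\log\log n)$ in 1985. Asano, Katoh, Tamaki and Tokuyama~\cite{asano} extended the range to $Q=\bigo(\log n/\log\log n)$ and also handled $Q=\Omega(n)$. Adamaszek, Czumaj and Lingas~\cite{acl} reached $Q\leq 2^{\log^{\delta}n}$, where $\delta>0$ depends on $\eps$. For unrestricted $Q$, Das and Mathieu~\cite{dm} obtained a scheme running in $n^{\log^{\bigo(1/\eps)}n}$ time, and Jayaprakash and Salavatipour~\cite{js} lowered the exponent to a fixed power of $\log n$. Sitters~\cite{sitters} then achieved $n^{f(\eps)\log\log n}$ time by a reduction to an uncapacitated problem, in which points must be covered by many paths with given ends. A PTAS for arbitrary capacity is known on trees~\cite{mz}.

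\paragraph{Contribution.}
We prove that the planar $\CVRP$ has a PTAS for arbitrary $Q$. Our method resembles an idea that Gawrychowski and Rusak~\cite{gr} used to solve the Euclidean TSP with few inner points exactly. They search over separators, and in every recursive call they use a matching-based argument to cut down the set of path endpoints that the call has to distinguish. In their setting few paths matter, and a cheapest matching identifies the endpoints to keep. In ours a separator may be crossed by $\Omega(n)$ tours that all matter. We therefore first make most of the paths interchangeable, and then match their crossings to a multiset with a short description. This loses a $1+\bigo(\eps/\log n)$ factor per level of the recursion and leaves polynomially many interfaces. As a by-product we get a PTAS for the bipartite TSP in the plane, for which we know only of constant-factor approximations~\cite{bs,cm}.

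\paragraph{Overview.}
In Section~\ref{sec:reduction} we remove the capacity of individual tours. We may assume that every tour follows one of constantly many coarse itineraries. Tours with the same itinerary can exchange customers cheaply, so only their total load has to be bounded. This leads to a covering problem with constantly many fleets of uncapacitated walks. The plan of reducing $\CVRP$ to uncapacitated covering is due to Sitters~\cite{sitters}. We prove the version that we need from scratch and do not rely on his results. In Section~\ref{sec:searching} we set up a dynamic program on Arora's shifted dissection~\cite{arora}. Its running time is governed by the number of ways in which walks may enter and leave a cell. In Section~\ref{sec:shrinking} we make this number polynomial. The bundles used there resemble the linear grouping of item sizes in bin packing~\cite{vl}, but we group positions along a separator.

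\paragraph{Assumptions.}
Coordinates are rational, and we suppress the polynomial dependence on their bit length. Distances are needed only up to a factor $1+\eps$, so we treat them as exactly computable. We write $|pq|$ for the distance between $p$ and $q$. The depot is the origin, no customer is located there, and $|p|$ is the distance from $p$ to the depot. Several customers may share a location, and a walk may pass a customer without serving it. Throughout, $n\geq 2$, the number $1/\eps\geq 2$ is an integer, and logarithms are binary.

\section{The reduction}\label{sec:reduction}

We reduce $\CVRP$ to the following problem, with $K$ depending only on $\eps$.

\begin{framed}
\noindent\emph{\textbf{Generalized Routing Problem}} $\GRP$
\\[5pt]
\noindent We are given a set $V$ of customers in the plane and $K$ \emph{fleets}. Fleet $\kappa$ has two nonempty multisets of points $S_\kappa$ and $T_\kappa$ of equal size, a set $V_\kappa\subseteq V$ of eligible customers, and a quota $q_\kappa$. Assign every customer to a fleet, and choose $|S_\kappa|$ polygonal walks for every fleet $\kappa$, so that the total length is minimum and:
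\begin{enumerate}
\item exactly $q_\kappa$ customers are assigned to $\kappa$, all of them from $V_\kappa$,
\item the starts of the walks of $\kappa$ form $S_\kappa$, and their ends form $T_\kappa$,
\item the union of the walks of $\kappa$ is connected and contains every customer assigned to $\kappa$.
\end{enumerate}
\end{framed}

The pairing of starts with ends is not prescribed. The \emph{size} of an instance is $s=|V|+\sum_\kappa|S_\kappa|$, and $\Delta$ denotes the diameter of the set of all its points. A \emph{$\gamma$-approximation} is an algorithm that returns a solution of length at most $(1+\gamma)W+\gamma\Delta$ whenever a solution of length $W$ exists.

The first step is to bound the distances from the depot. Let $R=2^{1/\eps}$. Reductions of this kind appear in~\cite{acl,bks,mz}.

\begin{lemma}\label{lem:rings}
In polynomial time we can compute at most $n$ partitions of the customers into \emph{rings}, such that the distances from the depot within a ring differ by a factor of at most $R$, and for one of the partitions the optima of the rings sum up to at most $(1+3\eps)\OPT$.
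\end{lemma}

\begin{proof}
Choose $u\in[0,1)$ uniformly at random, and put $p$ in the ring with index $\lfloor\eps\log|p|+u\rfloor$. Let $p$ and $q$ be consecutive customers on a tour of an optimal solution, named so that $|p|\leq|q|$. They fall into different rings with probability at most
\[
\eps\log\frac{|q|}{|p|}\;\leq\;\frac{3\eps}{2}\cdot\frac{|q|-|p|}{|p|}\;\leq\;\frac{3\eps}{2}\cdot\frac{|pq|}{|p|}.
\]
If they do, we replace the segment $pq$ by a path through the depot. This adds $|p|+|q|-|pq|\leq 2|p|$ to the length, so at most $3\eps|pq|$ in expectation. Afterwards every tour serves a single ring.

It remains to remove the randomness. Scale all ring boundaries up until one of them reaches a customer $p$. This does not change the partition, so it suffices to try, for every $p$, the rings given by the intervals $[\,|p|R^{j},|p|R^{j+1})$ with $j\in\mathbb{Z}$.
\qed
\end{proof}

We solve every ring separately. After scaling we may thus assume that $1\leq|p|\leq R$ for every customer $p$.

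An \emph{itinerary} is a sequence $g_0,\ldots,g_\ell$ of points of the grid $\eps^2\mathbb{Z}^2$ such that $g_0=g_\ell$ is the depot, $1\leq\ell\leq 2R/\eps^2$, and $|g_{i-1}g_i|\leq 2\eps$ for all $i$. There are $2^{2^{\bigo(1/\eps)}}$ itineraries. A tour \emph{follows} the itinerary if it consists of $\ell$ \emph{legs}, where the $i$-th leg goes from $g_{i-1}$ to $g_i$ and serves only customers within distance $2\eps$ of $g_{i-1}$. The \emph{load} of a leg or of a tour is the number of customers it serves.

\begin{lemma}\label{lem:itineraries}
There is a solution of length at most $(1+2\eps)^2\OPT$ in which every tour serves at least one customer and follows an itinerary contained in the disk of radius $R+1$ around the depot.
\end{lemma}

\begin{proof}
An optimal solution lies in the disk of radius $R$. Cut every tour after each stretch of length $R/\eps$, and join both loose ends of each cut to the depot. A cut costs at most $2R$, so the length grows by a factor of at most $1+2\eps$. Now every tour has length at most $R/\eps+2R\leq 2R/\eps$. Discard the tours that serve nobody.

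Divide a tour of length $\lambda$ into $\ell=\lceil\lambda/\eps\rceil$ stretches of equal length by points $x_0,\ldots,x_\ell$, where $x_0=x_\ell$ is the depot. Let $g_i$ be a grid point nearest to $x_i$, so $|x_ig_i|\leq\eps^2$. The $i$-th leg goes from $g_{i-1}$ to $x_{i-1}$, along the tour to $x_i$, and then to $g_i$. It stays within distance $\eps+2\eps^2\leq 2\eps$ of $g_{i-1}$. The added length is at most $2\eps^2(\ell-1)\leq 2\eps\lambda$.
\qed
\end{proof}

Next we show that, among tours with a common itinerary, it is enough to respect the capacity on average.

\begin{lemma}\label{lem:balance}
Suppose that $t$ tours follow the same itinerary and have total load at most $tQ$. In polynomial time we can replace them by $t$ tours that serve the same customers, have load at most $Q$ each, and are longer by at most $8\eps t$ in total.
\end{lemma}

\begin{proof}
Shortcut every leg so that its inner vertices are the customers it serves. We will \emph{retire} tours one at a time, each with load exactly $Q$. Hence the average load of the remaining tours is always at most $Q$. If one of them, $A$, has load greater than $Q$, then another one, $B$, has load less than $Q$.

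Exchanging the $i$-th legs of $A$ and $B$ does not change the total length. Let $a_i$ be the load that $A$ would have after exchanging the legs $1,\ldots,i$. Then $a_0>Q>a_\ell$. Take the smallest $i$ with $a_i\leq Q$ and exchange the legs $1,\ldots,i-1$. Now $A$ exceeds the capacity by $e=a_{i-1}-Q\leq a_{i-1}-a_i$. The last quantity is the load of the $i$-th leg of $A$ minus that of the $i$-th leg of $B$. So the $i$-th leg of $A$ serves at least $e$ customers. Move the last $e$ of them, in the same order, to the end of the $i$-th leg of $B$.

The move creates two new segments. All their endpoints are within distance $2\eps$ of $g_{i-1}$, so it costs at most $8\eps$. Both tours still follow the itinerary. The load of $A$ is now $Q$, and we retire it. This happens fewer than $t$ times.
\qed
\end{proof}

\begin{theorem}\label{thm:reduction}
A $(1+\bigo(\eps))$-approximate solution of $\CVRP$ can be computed in $n^{\bigo(K)}$ time plus $n^{\bigo(K)}$ calls to a $\gamma$-approximation for $\GRP$. Here $K=2^{2^{\bigo(1/\eps)}}$ and $\gamma=\eps/(3R)$, and every call has at most $K$ fleets and size $\bigo(nR/\eps^2)$.
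\end{theorem}

\begin{proof}
By Lemma~\ref{lem:rings} it suffices to handle one ring. Let $K$ be the total number of legs of all itineraries. For every itinerary $\tau$ we guess the number $t_\tau$ of tours following it, where $\sum_\tau t_\tau\leq n$. For each of its legs we guess the total load $q_{\tau,i}\leq n$ on this leg, where $\sum_i q_{\tau,i}\leq t_\tau Q$. There are $n^{\bigo(K)}$ guesses.

For every $\tau=(g_0,\ldots,g_\ell)$ with $t_\tau>0$ and every $i\in\{1,\ldots,\ell\}$ we create a fleet. It has $t_\tau$ starts at $g_{i-1}$, $t_\tau$ ends at $g_i$, and quota $q_{\tau,i}$. Its eligible customers are those within distance $2\eps$ of $g_{i-1}$. Given a solution of this instance, let every customer be served by one walk of its fleet that passes through it. Concatenate the walks of the fleets of $\tau$ into $t_\tau$ tours, and apply Lemma~\ref{lem:balance}. This gives a feasible solution of $\CVRP$. We return the best one over all guesses.

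Let $W$ be the length of the solution from Lemma~\ref{lem:itineraries}, and consider the guess that describes it. Each of its tours has length at least $2$, so $\sum_\tau t_\tau\leq W/2$ and $W\geq 2$. Its legs form a solution of the $\GRP$ instance, because all walks of a fleet have a common start and hence a connected union. Moreover $\Delta\leq 2R+2\leq 3R$. The solution we obtain therefore has length at most
\[
(1+\gamma)W+\eps+8\eps\cdot W/2\;\leq\;(1+6\eps)W\;=\;(1+\bigo(\eps))\OPT. \tag*{\qed}
\]
\end{proof}

\section{Searching over separators}\label{sec:searching}

Fix an instance of $\GRP$ with $\Delta>0$, and let $1/\gamma$ be an integer. Rescale so that $\Delta=s/\gamma$. Let $L$ be the smallest power of two greater than $\Delta$, and translate the instance into $[0,L)^2$. We also set
\[
m=\frac{\log(2L)}{\gamma},\qquad N=100sL^2 .
\]
A \emph{center} is a point of $(\mathbb{Z}+\frac12)^2$. The \emph{rounded instance} is obtained by moving every input point to the center of a unit square of $[0,L]^2$ that contains it. A solution of the rounded instance is \emph{simple} if:
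\begin{enumerate}
\item it consists of at most $4s$ segments, each joining two centers in $[0,L]^2$,
\item every customer is a vertex of a walk of its fleet,
\item any two walks of a fleet are joined by a chain of walks of that fleet in which consecutive walks have a common vertex.
\end{enumerate}

\begin{lemma}\label{lem:round}
If the original instance has a solution of length $W$, then the rounded instance has a simple solution of length at most $W+8s$. Conversely, any solution of the rounded instance can be turned into a solution of the original one by adding at most $2s$ to its length.
\end{lemma}

\begin{proof}
Mark both ends of every walk, and mark every customer on one walk of its fleet. The union of the walks of fleet $\kappa$ is connected, so there are $|S_\kappa|-1$ pairs of intersecting walks that form a spanning tree on the walks. For each pair, mark a common point on both walks. There are at most $4s$ marks in total. Shortcut the walks between consecutive marks, and project the marks onto the bounding box of the input. Neither step increases the length. Finally, move every mark to the center of its unit square, which costs at most $2$ per mark.

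For the converse, extend every walk to its true start and end, and reach every customer by going there and back from its center.
\qed
\end{proof}

From now on we work with the rounded instance. We recall the dissection of Arora~\cite{arora}. For a \emph{shift} $(a,b)\in\{0,\ldots,L-1\}^2$, the \emph{root} is the square $[-a,2L-a]\times[-b,2L-b]$. A square of side greater than $1$ is halved by a vertical segment, and then each half is halved by a horizontal segment. This gives a binary tree of closed rectangles, called \emph{cells}, whose leaves are unit squares. The segment that halves a cell is its \emph{separator}.

\begin{lemma}\label{lem:shift}
Let $e$ be a unit edge of the integer grid between two unit squares of $[0,L]^2$. For a uniformly random shift, the expected length of the separator containing $e$ is at most $2\log(2L)$.
\end{lemma}

\begin{proof}
There are $\log(2L)$ possible side lengths $\lambda\geq 2$ of a square cell. The separators of such a square and of its two halves have length at most $\lambda$. The line through $e$ is a middle line of squares of side $\lambda$ only if the relevant coordinate of the shift lies in one residue class modulo $\lambda$. This has probability at most $2/\lambda$. So each $\lambda$ contributes at most $2$.
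\qed
\end{proof}

We divide every separator $\sigma$ into $\min(m,|\sigma|/\gamma)$ equal intervals and call their endpoints the \emph{portals} of $\sigma$. In particular, both ends of $\sigma$ are portals, and consecutive portals are at distance at most $|\sigma|/m+\gamma$. For a cell $C$, let $\Pi(C)$ be the set of those portals of the separators of proper ancestors of $C$ that lie in $C$. They all lie on the boundary of $C$.

At most one of these separators meets the relative interior of a given side of $C$, and then it contains the whole side. Indeed, $C$ lies on one side of the line through each of them, and no two of them are collinear. Hence $|\Pi(C)|=\bigo(m)$ for every cell, $|\Pi(C)|=\bigo(1/\gamma)$ for a leaf, and $\Pi(C)=\emptyset$ for the root.

An \emph{arc} of a leaf $U$ is a directed segment between two distinct points, each of which is the center of $U$ or belongs to $\Pi(U)$. A \emph{plan} for a cell $C$ assigns every customer in $C$ to a fleet for which it is eligible. It also gives, for every fleet and every leaf below $C$, a multiset of arcs of that leaf, with multiplicities at most $N$. The length of a plan is the total length of its arcs. The \emph{excess} of a fleet at a point is the number of its arcs in the plan that start there minus the number that end there. A plan is \emph{balanced} if, for every fleet $\kappa$, the excess at every point $y\in C\setminus\Pi(C)$ equals the multiplicity of $y$ in $S_\kappa$ minus its multiplicity in $T_\kappa$.

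To keep track of connectivity, consider one fleet, and fix one of its starts as its \emph{anchor}. A center is \emph{required} if it is a start or an end of the fleet, or holds a customer assigned to the fleet. We define an equivalence relation $\sim_C$ on the set consisting of $\Pi(C)$ and the centers in $C$.
\begin{itemize}
\item If $C$ is a leaf, two points are equivalent if they coincide or lie in the same connected component of the union of the fleet's arcs in $C$.
\item If $C$ has children $C_1$ and $C_2$, take the equivalence generated by $\sim_{C_1}$ and $\sim_{C_2}$, and restrict it to $\Pi(C)$ and the centers.
\end{itemize}
A plan is \emph{viable} if, for every fleet, every required center in $C$ is equivalent to the anchor or to a point of $\Pi(C)$.

\begin{lemma}\label{lem:sound}
A balanced and viable plan for the root that meets all quotas can be turned, in polynomial time, into a solution of the rounded instance that is no longer than the plan.
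\end{lemma}

\begin{proof}
Consider a fleet $\kappa$. Subdividing its arcs where they meet each other or a center gives a directed multigraph. The root has no portals, so all required centers lie in the component of the anchor. Discard the other components. Pair $T_\kappa$ with $S_\kappa$ arbitrarily, and add an auxiliary arc from the end to the start of each pair. The multigraph is now connected, and every vertex has equal in-degree and out-degree. Removing the auxiliary arcs from an Euler tour leaves the desired $|S_\kappa|$ walks.
\qed
\end{proof}

Suppose that every cell $C$ has a list $\mathcal{E}(C)$ of integer vectors indexed by $\Pi(C)$. A plan for $C$ is \emph{admissible} if, for $C'=C$ and for every descendant $C'$ of $C$, its restriction to $C'$ is balanced and viable, and the vector of excesses of each fleet on $\Pi(C')$ belongs to $\mathcal{E}(C')$.

\begin{lemma}\label{lem:dp}
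If every list has at most $E$ vectors, then a shortest admissible plan for the root that meets all quotas can be found in $(E\,2^{m}N^{1/\gamma^2})^{\bigo(K)}$ time, if one exists.
\end{lemma}

\begin{proof}
The \emph{signature} of a plan for $C$ records, for every fleet:
\begin{enumerate}
\item the number of customers assigned to it, and its excess vector on $\Pi(C)$,
\item the partition of $\Pi(C)$ given by $\sim_C$,
\item for every block of this partition, whether it is equivalent to the anchor, and whether it is equivalent to a required center.
\end{enumerate}

We claim that the partition is noncrossing in the cyclic order along the boundary of $C$. In a leaf, different blocks lie in disjoint connected subsets of the square, so they cannot interleave. For a cell with children $C_1$ and $C_2$, draw the noncrossing partition of each $\Pi(C_i)$ by disjoint trees inside $C_i$, each touching the boundary only at the points of its block. Trees from different children can meet only at common portals. So different blocks of $\sim_C$ again lie in disjoint connected subsets of $C$, which proves the claim. There are at most $4^{|\Pi(C)|}$ noncrossing partitions, and hence $(NE\,2^{\bigo(m)})^{K}$ signatures of admissible plans.

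For every cell and every signature we compute a shortest admissible plan, bottom-up. A leaf has $\bigo(1/\gamma^2)$ possible arcs. We try all their multiplicities and all numbers of assigned customers, which gives $N^{\bigo(K/\gamma^2)}$ choices. Whether the customers can be assigned with the chosen numbers is a bipartite matching problem, and the signature does not depend on which assignment is taken.

Now let $C$ have children $C_1$ and $C_2$, and take admissible plans for both. Their signatures determine whether the union is admissible and, if so, its signature. Indeed, the numbers of customers and the excesses add up, and balance has to be checked only at the points of $(\Pi(C_1)\cup\Pi(C_2))\setminus\Pi(C)$. Blocks merge through common portals. The union is viable exactly when every merged class containing a required center also contains the anchor or a point of $\Pi(C)$. It therefore suffices to try all pairs of stored plans. There are $\bigo(L^2)$ cells, and the bound follows.
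\qed
\end{proof}

If all excess vectors are allowed, then $E=N^{\Theta(m)}$, and Lemma~\ref{lem:dp} gives only quasi-polynomial time. Keeping each excess up to a factor $1+1/m$ would still take $\Theta(\log\log N)$ bits per portal. We can afford only a constant number.

\section{Shrinking the interfaces}\label{sec:shrinking}

A vector indexed by a set of at most $m+1$ portals is \emph{bundled} if it equals $\beta u+re$, where $\beta,r\in\{0,\ldots,N\}$, the vector $u$ has nonnegative integer entries with sum at most $m$, and $e$ is a standard basis vector or zero. We think of it as at most $m$ bundles of the same size $\beta$, together with one remainder. There are at most
\[
(N+1)^2(m+2)\binom{2m+1}{m}=2^{\bigo(m)}N^2
\]
bundled vectors. Restricting a bundled vector to a subset of the portals gives a bundled vector. This matters because a cell usually sees only a part of a separator.

\begin{lemma}\label{lem:match}
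Any multiset of $f\leq N$ points on a separator $\sigma$ can be matched to portals of $\sigma$, so that the numbers of points matched to the individual portals form a bundled vector, and the total distance between the points and their portals is at most $f\,(2|\sigma|/m+\gamma)$.
\end{lemma}

\begin{proof}
Assume that $f>0$ and let $\beta=\lceil f/m\rceil$. Sort the points along $\sigma$ and cut the sequence into groups of $\beta$ consecutive points, followed by a remainder of fewer than $\beta$ points. There are at most $m$ full groups. Match each group, including the remainder, to a portal nearest to its first point. The resulting vector is bundled.

Moving all points of a group to its first point costs at most $\beta-1$ times the length of the interval spanned by the group. These intervals have disjoint interiors, so the total is at most $(\beta-1)|\sigma|\leq f|\sigma|/m$. Moving on to the portals costs at most $|\sigma|/m+\gamma$ per point.
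\qed
\end{proof}

We now define $\mathcal{E}(C)$. It consists of the integer vectors on $\Pi(C)$ whose entries at the corners of $C$ have absolute value at most $N$, and whose restriction to the relative interior of each side of $C$ is a difference of two bundled vectors. A cell has four sides and four corners, so the list has at most
\begin{equation}\label{eq:E}
E=2^{\bigo(m)}N^{\bigo(1)}=N^{\bigo(1/\gamma)}
\end{equation}
vectors, and it can be generated in the same time.

\begin{lemma}\label{lem:structure}
If the rounded instance has a simple solution of length $W'$, then for some shift there is an admissible plan for the root that meets all quotas and has length at most $(1+15\gamma)W'$.
\end{lemma}

\begin{proof}
View every walk as a sequence of \emph{visits} to leaves. Consecutive visits are to leaves that share a unit edge, and they are separated by a \emph{transition} at a point of this edge. When a walk passes diagonally through a grid point, we insert a visit of length zero to one of the two other leaves at this point. The \emph{separator of a transition} is the separator containing the shared edge. Equivalently, it is the separator of the lowest common ancestor of the two leaves.

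Call these transitions \emph{original}. They do not depend on the shift. A segment between two centers whose coordinates differ by $d_1$ and $d_2$ has $|d_1|+|d_2|$ of them. So there are at most $\sqrt2\,W'$ original transitions, and also at most $8sL\leq N$.

\paragraph{Moving the transitions.}
For every separator $\sigma$, every fleet, and each of the two directions of crossing $\sigma$, apply Lemma~\ref{lem:match} to the points of the corresponding original transitions. Suppose that a transition at $x$ is matched to the portal $y$. We replace it by a detour. The walk runs along $\sigma$ from $x$ to $y$ through the leaves on the side it comes from. It crosses $\sigma$ at $y$, and then runs back to $x$ through the leaves on the other side. We call the transition at $y$ \emph{moved}.

A detour also creates transitions between consecutive leaves on the same side of $\sigma$, which we call \emph{lateral}. The separator of a lateral transition is perpendicular to $\sigma$ and lies inside one child of the cell halved by $\sigma$. So it ends on $\sigma$, exactly at the point of the transition. Thus every lateral transition takes place at an end of its separator. This point is already a portal, so lateral transitions are left where they are and need no detours of their own.

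A detour has length $2|xy|$. By Lemma~\ref{lem:match}, we can charge $4|\sigma|/m+2\gamma$ to every original transition, where $\sigma$ is its separator. For a random shift, Lemma~\ref{lem:shift} bounds the expected charge by $8\log(2L)/m+2\gamma=10\gamma$. Hence for some shift all detours together have length at most $10\sqrt2\,\gamma W'\leq 15\gamma W'$. Fix such a shift.

\paragraph{The plan.}
Every transition now takes place at a portal of its separator. This portal belongs to $\Pi(C)$ for every cell $C$ that contains exactly one of the two leaves. Replace each visit by a single arc between its first and last point. If the visit contains a vertex of the simple solution, which must be the center of the leaf, use two arcs through this center instead. Omit arcs of length zero, and keep the assignment of customers. This does not increase the length. A detour adds at most $4L$ visits, so the number of arcs is at most $2(s+8sL+32sL^2)\leq N$. We have obtained a plan for the root that meets all quotas.

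\paragraph{Admissibility.}
Fix a cell $C$ and a fleet. The visits to leaves below $C$ form maximal \emph{pieces} of walks. A piece begins at the start of its walk or at a point of $\Pi(C)$, and it finishes at the end of its walk or at a point of $\Pi(C)$. So the restriction of the plan to $C$ is balanced. Its excess at $y\in\Pi(C)$ is the number of transitions into $C$ at $y$ minus the number of transitions out of $C$ at $y$. In particular, its absolute value is at most $N$.

By induction on the height of $C$, the two ends of a piece and the vertices of the simple solution on it are all equivalent under $\sim_C$. Since the solution is simple, every required center in $C$ is joined to the anchor by a chain of walks that meet at such vertices. Follow this chain. We either reach the anchor using only pieces in $C$, or arrive at a point of $\Pi(C)$ first. So the restriction is viable.

Finally, let $y\in\Pi(C)$ lie in the relative interior of a side of $C$, and let $\sigma$ be the separator containing this side. The separator of a transition into or out of $C$ belongs to a proper ancestor of $C$. For a transition at $y$ it must therefore be $\sigma$. As $y$ is not an end of $\sigma$, the transition is not lateral, so it is moved. Conversely, every moved transition of $\sigma$ at $y$ enters or leaves $C$. Consequently, on the relative interior of this side, the excess vector is the difference of the restrictions of the two bundled vectors that Lemma~\ref{lem:match} produced for $\sigma$, one for each direction. So the excess vector belongs to $\mathcal{E}(C)$.
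\qed
\end{proof}

\begin{algorithm}[t]
\caption{Approximating $\GRP$.}
\label{alg}
\begin{algorithmic}[1]
\State Rescale and round the instance.
\ForAll{shifts $(a,b)\in\{0,\ldots,L-1\}^2$}
\State Build the cells, the portals, and the lists $\mathcal{E}(C)$.
\State Find a shortest admissible plan meeting all quotas. \Comment{Lemma~\ref{lem:dp}}
\EndFor
\State Turn the shortest plan found into walks. \Comment{Lemma~\ref{lem:sound}}
\State Undo the rounding and \textbf{return} the solution. \Comment{Lemma~\ref{lem:round}}
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:grp}
For every integer $1/\gamma\geq 2$, there is a deterministic $\gamma$-approximation for $\GRP$ that runs in $(s/\gamma)^{\bigo(K/\gamma^2)}$ time.
\end{theorem}

\begin{proof}
If $\Delta=0$, only the assignment has to be found, which is a bipartite matching problem. Otherwise run Algorithm~\ref{alg}. Since $N=(s/\gamma)^{\bigo(1)}$, the running time follows from Lemma~\ref{lem:dp} and~\eqref{eq:E}. Suppose that there is a solution of length $W$. By Lemmas~\ref{lem:round}, \ref{lem:sound} and~\ref{lem:structure}, the returned solution has length at most $(1+15\gamma)(W+8s)+2s$. After the rescaling $s=\gamma\Delta$, so for $\gamma\leq 1/15$ this is at most $(1+15\gamma)W+18\gamma\Delta$. It remains to use $\gamma/18$ in place of $\gamma$.
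\qed
\end{proof}

The case of one fleet already has an application. In the \emph{bipartite TSP} we are given $n$ red and $n$ blue points, and we look for a shortest tour through all of them in which the colors alternate.

\begin{corollary}
The bipartite TSP in the Euclidean plane can be $(1+\eps)$-approximated in $(n/\eps)^{\bigo(1/\eps^2)}$ time.
\end{corollary}

\begin{proof}
Take one fleet and no customers, with two starts at every red point and two ends at every blue point. Directing the edges of an optimal tour from red to blue gives a solution of length $\OPT$, and $\Delta\leq\OPT$. So Theorem~\ref{thm:grp} with $\gamma=\eps/2$ returns $2n$ walks of total length at most $(1+\eps)\OPT$.

Regarded as edges between their starts and ends, these walks form a disjoint union of alternating cycles on the $2n$ points. Suppose that there is more than one cycle. The union of the walks is connected, so two walks from different cycles have a common point. Exchanging their parts after this point merges the two cycles, and changes neither the length nor the union. When one cycle remains, we straighten its walks.
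\qed
\end{proof}

Combining Theorems~\ref{thm:reduction} and~\ref{thm:grp}, and dividing $\eps$ by a constant, gives the main result.

\begin{theorem}
For every $\eps>0$ and every capacity $Q$, a $(1+\eps)$-approximate solution of $\CVRP$ in the Euclidean plane can be computed deterministically in $n^{f(\eps)}$ time, where $f(\eps)=2^{2^{\bigo(1/\eps)}}$.
\end{theorem}

The proof uses that a separator is a segment, on which $\bigo(\log n)$ portals suffice. It does not give a PTAS in three or more dimensions.

\begin{thebibliography}{99}

\bibitem{acl}
Adamaszek, A., Czumaj, A., Lingas, A.: PTAS for $k$-tour cover problem on the plane for moderately large values of $k$. International Journal of Foundations of Computer Science 21(6), 893--904 (2010)

\bibitem{arora}
Arora, S.: Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. Journal of the ACM 45(5), 753--782 (1998)

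\bibitem{asano}
Asano, T., Katoh, N., Tamaki, H., Tokuyama, T.: Covering points in the plane by $k$-tours: towards a polynomial time approximation scheme for general $k$. In: STOC 1997, pp. 275--283

\bibitem{bs}
Baltz, A., Srivastav, A.: Approximation algorithms for the Euclidean bipartite TSP. Operations Research Letters 33(4), 403--410 (2005)

\bibitem{bks}
Becker, A., Klein, P.N., Schild, A.: A PTAS for bounded-capacity vehicle routing in planar graphs. In: WADS 2019, pp. 99--111

\bibitem{cm}
Chalasani, P., Motwani, R.: Approximating capacitated routing and delivery problems. SIAM Journal on Computing 28(6), 2133--2149 (1999)

\bibitem{dm}
Das, A., Mathieu, C.: A quasipolynomial time approximation scheme for Euclidean capacitated vehicle routing. Algorithmica 73(1), 115--142 (2015)

\bibitem{vl}
Fernandez de la Vega, W., Lueker, G.S.: Bin packing can be solved within $1+\eps$ in linear time. Combinatorica 1(4), 349--355 (1981)

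\bibitem{gr}
Gawrychowski, P., Rusak, D.: Euclidean TSP with few inner points in linear space. arXiv:1406.2154 (2014)

\bibitem{hr}
Haimovich, M., Rinnooy Kan, A.H.G.: Bounds and heuristics for capacitated routing problems. Mathematics of Operations Research 10(4), 527--542 (1985)

\bibitem{js}
Jayaprakash, A., Salavatipour, M.R.: Approximation schemes for capacitated vehicle routing on graphs of bounded treewidth, bounded doubling, or highway dimension. ACM Transactions on Algorithms 19(2) (2023)

\bibitem{mz}
Mathieu, C., Zhou, H.: A PTAS for capacitated vehicle routing on trees. ACM Transactions on Algorithms 19(2) (2023)

\bibitem{sitters}
Sitters, R.: An $n^{O(\log\log n)}$ time approximation scheme for capacitated VRP in the Euclidean plane. arXiv preprint (2025)

\end{thebibliography}

\end{document}
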